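# Global $+$-regularity of regular Fano schemes in large residue characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a regular integral scheme of dimension $n$ with ample anticanonical sheaf, projective over an excellent local ring whose residue field is perfect of characteristic $p$. We prove that $X$ is globally $+$-regular once $p$ exceeds a constant depending only on $n$. The closed fiber may be nonreduced, and the base may have any dimension and any ramification. Kawamata–Viehweg vanishing on $X$ follows.

## 1. Introduction

In this paper, dimension always means absolute dimension. Thus a family of surfaces over a DVR has dimension three.

Global $+$-regularity was introduced in [BMP+23] and [TY23] to play the role in mixed characteristic that global $F$-regularity plays in characteristic $p$. It requires the structure sheaf to split off from every finite cover. By a theorem of Bhatt [Bha20], this restores the vanishing theorems on which birational geometry relies. It is therefore a basic problem to decide which Fano schemes have this property.

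Not all of them do: in every positive characteristic, some smooth Fano variety violates Kodaira vanishing [Tot19]. A fixed complex Fano manifold has globally $F$-regular reductions modulo almost all primes [Smi00, SS10], but the excluded primes depend on the manifold.

Uniform results have been proved in low dimension or for special equations. Over a field, Tanaka [Tan26] showed that smooth Fano threefolds are globally $F$-regular for $p>11$. For singular surfaces and threefolds in large characteristic, see [CTW17], [Jia26], and the work of Liu discussed in the latter. In mixed characteristic, Yoshikawa [Yos26] treated unramified lifts of smooth Fano hypersurfaces, when $p$ is at least their dimension and does not divide their degree.

The closest result to ours, and our starting point, is due to Onuki [Onu26]. He proved that a regular three-dimensional Fano scheme flat over $W(k)$, with $k$ algebraically closed, is globally $+$-regular if $p>2$ and the closed fiber is reduced. His proof classifies the closed fiber and uses quasi-$F$-splitting.

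We settle the problem for regular schemes of every dimension when $p$ is large.

**Theorem A.** *For every $n\ge1$ there is an integer $p_0(n)$ with the following property. Let $R$ be an excellent local ring with a dualizing complex, whose residue field is perfect of characteristic $p\ge p_0(n)$. Let $X$ be a regular integral projective $R$-scheme with $H^0(X,\mathcal O_X)=R$ and $\dim X\le n$, and suppose that $-K_X$ is ample. Then $X$ is globally $+$-regular.*

*Moreover, for every effective divisor $\Gamma$ on $X$, the pair $(X,\varepsilon\Gamma)$ is globally $+$-regular for all small rational $\varepsilon>0$.*

The ring $R$ may have mixed or equal characteristic, and $X$ need not be flat over it. So Theorem A covers regular models of Fano varieties over arbitrarily ramified DVRs. It also covers Mori fiber spaces, divisorial contractions and flipping contractions with regular source.

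**Theorem B.** *Let $X$ and $R$ be as in Theorem A.*

1. *If $A$ is a nef and big divisor, then $H^i(X,K_X+A)=0$ for $i>0$. In particular, $H^i(X,\mathcal O_X)=0$ for $i>0$.*
2. *The ring $R$ is a splinter, and hence Cohen–Macaulay.*
3. *If $R$ is $F$-finite of characteristic $p$, then $X$ is globally $F$-regular.*

The constant $p_0(n)$ must tend to infinity with $n$ (Example 6.4). Ampleness cannot be weakened to nefness and bigness, even for $n=3$ (Example 6.5). Our proof gives no explicit value of $p_0(n)$, so it does not recover the explicit ranges of primes quoted above.

### 1.1. Idea of the proof of Theorem A

We compare $X$ with a formal scheme of characteristic zero. The argument does not require a bound on $X$ or on its closed fiber. It only bounds the infinitesimal neighborhoods of one closed subscheme.

First, we show that $-bK_X$ is very ample, with equations of bounded degree, for some $b=b(n)$. This holds for every $p$. The key point is an inequality $M\le M/2+\mathrm{const}(n)$ for the threshold $M$ beyond which all multiples of $-K_X$ are globally generated. We construct sections with an isolated common zero of high order, as Siu [Siu96] and Demailly [Dem96] do over $\mathbb C$, and we borrow the cutting-down idea of Angehrn–Siu [AS95].

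Next, fix a closed point $x$, and let $\mathfrak a$ be the base ideal of the sections of $-bK_X$ vanishing to order $2nb+1$ at $x$. Its log canonical threshold is less than $1/(2b)$. We prove that each thickening $V(\mathfrak a^j)$ has complexity bounded in terms of $n$ and $j$.

Finally, suppose that there are counterexamples with $p\to\infty$. The ultraproducts of their thickenings form a regular formal scheme over $\mathbb Q$. This is a global version of the cataproducts of Schoutens [Sch10], who also used ultraproducts to prove statements in large residue characteristic [Sch03]. We principalize $\mathfrak a$ on this formal scheme by Temkin's theorem [Tem18] and carry the resolution back. After a small perturbation, a single divisor $S$ computes the threshold, and $S$ is the reduction of a fixed smooth variety of characteristic zero. The method of Hara [Har98] and Mehta–Srinivas [MS97] applies to $S$, and Bhatt's vanishing theorem transfers its conclusion to $X$.

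### 1.2. Outline of the paper

Section 2 collects what we need about absolute integral closures. Section 3 gives a criterion for global $+$-regularity in terms of one divisor on a resolution. Section 4 treats anticanonical linear systems, and Section 5 bounds the thickenings. Section 6 passes to characteristic zero and proves Theorems A and B.

## 2. Preliminaries

We use the following conventions.

- For a point $y$ of a scheme $X$, we write $(\mathcal O_y,\mathfrak m_y)$ for its local ring.
- If $X$ is projective over a local ring $(R,\mathfrak m,k)$, then $H^i_{\mathfrak m}(X,-)$ is cohomology with supports in the closed fiber $X_k$. Positivity of divisors is always relative to $R$.
- For $X$ regular and integral, $X^+$ is its normalization in an algebraic closure of its function field. A $\mathbb Q$-divisor $G$ on $X$ defines an invertible sheaf $\mathcal O_{X^+}(G)$, whose cohomology we write as $H^i(X^+,G)$. Every $g\in H^0(X^+,G)$ has roots $g^{1/q}\in H^0(X^+,G/q)$.
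- A section of an invertible sheaf *lies in* an ideal of $\mathcal O_y$ or $\mathcal O_y^+$ if it does so after a local trivialization.

### 2.1. Global $+$-regularity

**Definition 2.1** ([BMP+23]). Let $X$ be an excellent normal integral scheme and $\Delta\ge0$ a $\mathbb Q$-divisor. The pair $(X,\Delta)$ is *globally $+$-regular* if $\mathcal O_X\to\rho_*\mathcal O_Z(\lfloor\rho^*\Delta\rfloor)$ splits for every finite surjection $\rho\colon Z\to X$ with $Z$ normal and integral.

**Setting 2.2.** The ring $(R,\mathfrak m,k)$ is a complete Noetherian local domain, with $k$ algebraically closed of characteristic $p>0$. The scheme $X$ is regular, integral and projective over $R$, of dimension $n\ge1$, and $H^0(X,\mathcal O_X)=R$.

By the dimension formula, $\dim\mathcal O_y=n$ for every closed point $y\in X$.

**Lemma 2.3.** *Let $X$ and $R$ be as in Theorem A, with $p>0$ arbitrary. Let $R_1$ be the completed strict henselization of $R$, and put $R'=R_1[[t_1,\dots,t_r]]$ and $X'=X\otimes_RR'$. Then $X'$ is regular and integral of dimension $\dim X+r$, with $H^0(X',\mathcal O_{X'})=R'$ and $-K_{X'}$ ample. A pair $(X,\Delta)$ is globally $+$-regular if its pullback to $X'$ is.*

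*Proof.* The residue field $k$ is perfect, so the fibers of the flat map $X'\to X$ over closed points are finite disjoint unions of copies of $\operatorname{Spec}\bar k[[t_1,\dots,t_r]]$. Hence $X'$ is regular of the stated dimension, and $\omega_X$ pulls back to $\omega_{X'}$. Flat base change gives $H^0(X',\mathcal O_{X'})=R'$, so $X'$ is connected.

The splitting in Definition 2.1 amounts to the surjectivity of
$$\operatorname{Hom}(\rho_*\mathcal O_Z(\lfloor\rho^*\Delta\rfloor),\mathcal O_X)\to R,$$
which can be tested after tensoring with $R'$. There it follows from the splitting for the normalization of a component of $Z\otimes_RR'$ dominating $X'$. ∎

For the rest of this section we work in Setting 2.2. Let $E$ be the injective hull of $k$ over $R$. For a coherent sheaf $\mathcal F$, Grothendieck duality and local duality give
$$\operatorname{Hom}_R(H^i_{\mathfrak m}(X,\mathcal F),E)\simeq\operatorname{Ext}^{n-i}(\mathcal F,\omega_X);\tag{2.1}$$
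see [BMP+23, §2.1]. We use three consequences.

- **(D1)** We have $H^n_{\mathfrak m}(X,K_X)\simeq E$. For a divisor $A$, multiplication makes $H^0(X,K_X+A)$ and $H^n_{\mathfrak m}(X,-A)$ Matlis dual.
- **(D2)** Let $y$ be a closed point and $J$ an $\mathfrak m_y$-primary ideal. A section of $K_X+A$ lies in $J$ if and only if it annihilates the image in $H^n_{\mathfrak m}(X,-A)$ of the submodule $\operatorname{Ann}J\subset H^n_y(X,-A)$ of classes killed by $J$.
- **(D3)** The pair $(X,\Delta)$ is globally $+$-regular if and only if $H^n_{\mathfrak m}(X,K_X)\to H^n_{\mathfrak m}(X^+,K_X+\Delta)$ is injective.

### 2.2. Absolute integral closures

**Theorem 2.4** ([HH92], [Bha20], [BMP+23, Theorem C]). *Let $i<n$. Then $H^i_{\mathfrak m}(X^+,-A)=0$ for every ample $\mathbb Q$-divisor $A$ on $X$, and $H^i_{\mathfrak m_y}(\mathcal O_y^+)=0$ for every closed point $y$.*

The case of a $\mathbb Q$-divisor reduces to that of a line bundle on a finite cover.

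**Lemma 2.5.** *Let $y$ be a closed point and $J$ an $\mathfrak m_y$-primary ideal.*

1. *We have $J\mathcal O_y^+\cap\mathcal O_y=J$, and $H^n_{\mathfrak m_y}(\mathcal O_y)\to H^n_{\mathfrak m_y}(\mathcal O_y^+)$ is injective.*
2. *An element $g\in\mathcal O_y^+$ lies in $J\mathcal O_y^+$ if and only if it kills the image of $\operatorname{Ann}J\subset H^n_{\mathfrak m_y}(\mathcal O_y)$.*

*Proof.* By Theorem 2.4, a regular system of parameters has no higher Koszul homology on $\mathcal O_y^+$. So $\operatorname{Tor}_1^{\mathcal O_y}(k,\mathcal O_y^+)=0$. Also $\mathfrak m_y\mathcal O_y^+\ne\mathcal O_y^+$. Therefore $-\otimes\mathcal O_y^+$ is exact and faithful on $\mathfrak m_y$-power torsion modules, which gives (1).

For (2), generators of $\operatorname{Ann}J$ define an embedding of $\mathcal O_y/J$ into a finite sum of copies of $H^n_{\mathfrak m_y}(\mathcal O_y)$. It remains injective after tensoring with $\mathcal O_y^+$. ∎

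We also need a weak form of the Briançon–Skoda theorem for plus closure.

**Theorem 2.6** ([HH95, Theorem 7.1], [Hei97, Theorem 2.13]; see also [RS24]). *Let $J\subset\mathcal O_y^+$ be an ideal generated by $l$ elements and containing a power of $\mathfrak m_y$. Every element of $\mathcal O_y^+$ integral over $J^{l+1}$ lies in $J$.*

Apply this to the ideal generated by the $s$-th powers of a regular system of parameters. We obtain
$$f\in\mathfrak m_y^{\,qs(n+1)}\quad\Longrightarrow\quad f^{1/q}\in\mathfrak m_y^s\mathcal O_y^+.\tag{2.2}$$

### 2.3. Stable sections

Fix an ample divisor $L$ on $X$.

**Lemma 2.7.** *Let $f_i\in H^0(X^+,t_iL)$ be finitely many sections, with $t_i\in\mathbb Q_{\ge0}$. Suppose that the image in $X$ of their common zero locus meets $X_k$ in a finite set. Let $A$ be a $\mathbb Q$-divisor such that $A-(\sum t_i)L$ is ample, and let $y$ be a closed point. Then*
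$$H^n_y(X^+,-A)\to H^n_{\mathfrak m}(X^+,-A)$$
*is injective on the classes killed by all the $f_i$.*

*Proof.* Let $\Sigma$ be the union of that finite set with $\{y\}$. Consider the Koszul complex
$$\mathcal K=\Big[\mathcal O_{X^+}(-A)\to\bigoplus_i\mathcal O_{X^+}(-A+t_iL)\to\cdots\Big],$$
starting in degree $0$ and pushed forward to $X$. The support of its cohomology meets $X_k$ inside $\Sigma$. Hence $H^n_\Sigma(\mathcal K)\simeq H^n_{\mathfrak m}(\mathcal K)$.

By Theorem 2.4, no term of $\mathcal K$ has cohomology below degree $n$ with either support. So the two sides are the submodules of $H^n_\Sigma(X^+,-A)$ and $H^n_{\mathfrak m}(X^+,-A)$ killed by all the $f_i$. ∎

**Definition 2.8.** Let $A$ be a divisor, $G$ a $\mathbb Q$-divisor, and $g\in H^0(X^+,G)$. We define $\mathbf B(A;g)\subset H^0(X,K_X+A)$ as the annihilator, under (D1), of the kernel of
$$g\colon H^n_{\mathfrak m}(X,-A)\to H^n_{\mathfrak m}(X^+,G-A).$$

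This is a variant of the module $\mathbf B^0$ of [BMP+23]. The next lemma is a form of the global generation of test ideals due to Hacon–Lamarche–Schwede [HLS21].

**Lemma 2.9.** *Let $y$ be a closed point and $J$ an $\mathfrak m_y$-primary ideal.*

1. *If $g$ lies in $J\mathcal O_y^+$, then every section in $\mathbf B(A;g)$ lies in $J$.*
2. *The converse holds if, for some integer $M\ge1$, the divisor $ML$ is globally generated and $A-G-nML$ is ample.*

*Proof.* Part (1) follows from (D2).

For (2), suppose that $g\notin J\mathcal O_y^+$. By Lemma 2.5 there is a class $\eta\in H^n_y(X,-A)$ with $J\eta=0$ and $g\eta\ne0$. After multiplying $\eta$ by an element of $\mathcal O_y$, we may assume that $\mathfrak m_yg\eta=0$.

The morphism defined by $ML$ is finite. So $n$ general sections of $ML$ vanishing at $y$ have finitely many common zeros on $X_k$. They kill $g\eta$, and Lemma 2.7 shows that $g\eta$ is nonzero in $H^n_{\mathfrak m}(X^+,G-A)$. By Matlis duality, some section in $\mathbf B(A;g)$ does not annihilate the image of $\eta$. By (D2), this section does not lie in $J$. ∎

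## 3. A criterion for global $+$-regularity

**Definition 3.1.** Let $S$ be a smooth projective variety of dimension $d$ over an algebraically closed field of characteristic $p>0$. We call a $\mathbb Q$-divisor $A$ on $S$ *$+$-injective* if, for every effective divisor $\Gamma$ on $S$, the map
$$H^d(S,\lfloor-A\rfloor)\to H^d(S^+,-A+\varepsilon\Gamma)$$
is injective for all small rational $\varepsilon>0$.

The following argument is dual to the lifting of sections in [BMP+23, Theorem D].

**Proposition 3.2.** *In Setting 2.2, let $\mu\colon Y\to X$ be a projective birational morphism with $Y$ regular and integral. Let $D\ge0$ be a $\mathbb Q$-divisor on $Y$ satisfying the following conditions.*

1. *The divisor $A=-\mu^*K_X-D$ is ample.*
2. *We have $D-K_{Y/X}=S+B$ with simple normal crossing support, where $S$ is a prime divisor contained in $Y_k$, the support of $B$ does not contain $S$, and all coefficients of $B$ are less than $1$.*
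3. *The divisor $A_S=-(K_S+B|_S)$ is $+$-injective.*

*Then $(X,\varepsilon\Gamma)$ is globally $+$-regular for every effective divisor $\Gamma$ and all small rational $\varepsilon>0$.*

*Proof.* Put $P=\lceil-B\rceil$. Then $0\le P\le K_{Y/X}$, so $P$ is exceptional. Write $\mu^*\Gamma=\gamma S+\Gamma'$, where $\Gamma'\ge0$ does not contain $S$.

Choose $\varepsilon$ so small that $\varepsilon\gamma\le\frac12$, that $A'=A-\varepsilon\Gamma'$ is ample, and that the injectivity in Definition 3.1 holds for $\Gamma'|_S$. We have $-A'=K_Y+S+B+\varepsilon\Gamma'$. This gives a commutative diagram with exact rows, which defines $\mathcal Q$:
$$\begin{array}{ccccccc}
0\to&\mathcal O_Y(K_Y-P)&\to&\mathcal O_Y(K_Y+S-P)&\to&\mathcal O_S(K_S-P|_S)&\to0\\
&\downarrow&&\downarrow&&\downarrow\\
0\to&\mathcal O_{Y^+}(-A'-\tfrac12S)&\to&\mathcal O_{Y^+}(-A')&\to&\mathcal Q&\to0.
\end{array}$$

An integral closed subscheme of $Y^+$ with image $S$ is an absolute integral closure $S^+$. Restriction to it gives a map $\mathcal Q\to\mathcal O_{S^+}(-A_S+\varepsilon\Gamma'|_S)$. Since $K_S-P|_S=\lfloor-A_S\rfloor$, condition (3) shows that
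$$N:=H^{n-1}(S,K_S-P|_S)\to H^{n-1}_{\mathfrak m}(Y^+,\mathcal Q)$$
is injective. By Theorem 2.4, the target injects into $H^n_{\mathfrak m}(Y^+,-A'-\frac12S)$. Therefore the composite
$$N\to H^n_{\mathfrak m}(Y,K_Y-P)\xrightarrow{\ \alpha\ }H^n_{\mathfrak m}(Y^+,-A'-\tfrac12S)$$
is injective. Moreover $N\ne0$, because $N$ is dual to $H^0(S,P|_S)$.

The pullback $H^n_{\mathfrak m}(X,K_X)\to H^n_{\mathfrak m}(Y,K_Y-P)$ is an isomorphism, being dual to $H^0(Y,P)=H^0(X,\mathcal O_X)$. So the source of $\alpha$ is $E$. Every nonzero submodule of $E$ contains the socle, and $\alpha$ is injective on one such submodule. Hence $\alpha$ is injective.

Finally, $D\ge S$ gives
$$-A'-\tfrac12S=\mu^*K_X+D-\tfrac12S+\varepsilon\Gamma'\ \ge\ \mu^*(K_X+\varepsilon\Gamma).$$
Thus the injection $H^n_{\mathfrak m}(X,K_X)\to H^n_{\mathfrak m}(Y^+,-A'-\frac12S)$ factors through $H^n_{\mathfrak m}(X^+,K_X+\varepsilon\Gamma)$. We conclude by (D3). ∎

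Condition (3) holds for reductions from characteristic zero. This is essentially due to Hara [Har98] and Mehta–Srinivas [MS97]; we prove the form that we need.

**Proposition 3.3.** *Let $S$ be a smooth projective variety of dimension $d\ge1$ over an algebraically closed field of characteristic zero. Let $A$ be an ample $\mathbb Q$-divisor whose fractional part has simple normal crossing support. Then $(S,A)$ has a model over a finitely generated subring $C$ such that $A_k$ is $+$-injective on $S_k$ for every homomorphism from $C$ to an algebraically closed field $k$ of positive characteristic.*

*Proof.* Take a Kawamata cover $\rho\colon S'\to S$ with $S'$ smooth and $\rho^*A$ integral [Laz04, Proposition 4.1.12]. Once $\deg\rho$ is inverted in $C$, the trace splits $\mathcal O_S(\lfloor-A\rfloor)\to\rho_*\mathcal O_{S'}(-\rho^*A)$. So we may assume that $A$ is integral.

Choose a smooth projective model with geometrically integral fibers and $A$ relatively ample, where $C$ is smooth over $\mathbb Z$. By Serre vanishing over $C$, base change and duality, there is an integer $m_1\ge d$ such that
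$$H^j(S_k,\Omega^a(-mA))=0\qquad(j<d,\ m\ge m_1)$$
for all $a$ and all $k$. Invert $m_1!$ in $C$. From now on write $S$ for $S_k$, where $\operatorname{char}k=p>m_1$.

The variety $S$ lifts to $W_2(k)$ and $d<p$. By Deligne–Illusie [DI87], the map $\mathcal O_S\to F_*\Omega_S^\bullet$ splits in the derived category. For $m\ge1$, consider
$$H^d(S,-mA)\to\mathbb H^d\big(S,F_*\Omega_S^\bullet\otimes\mathcal O_S(-mA)\big)\to H^d(S,-pmA).$$
The first map is injective by the splitting. The second is injective because $H^{d-a}(S,\Omega^a(-pmA))=0$ for $a\ge1$. So Frobenius is injective on $H^d(S,-mA)$ for every $m\ge1$.

Given $\Gamma$, choose an integer $j$ exceeding its multiplicity at every point, and let $g=1\in H^0(S^+,\Gamma/j)$. Locally $g$ is a $j$-th root of an equation of $\Gamma$. By Lemma 2.5(1), it lies in $\mathfrak m_y\mathcal O_y^+$ for no closed point $y$. By Lemma 2.9(2), the space $\mathbf B(m_0A;g)$ generates $\mathcal O_S(K_S+m_0A)$ for some $m_0$.

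Multiplication by sections of $(m-m_0)A$ carries $\mathbf B(m_0A;g)$ into $\mathbf B(mA;g)$. For $m\gg0$ these products span $H^0(S,K_S+mA)$, by Serre vanishing. Hence
$$H^d(S,-mA)\to H^d(S^+,-mA+\Gamma/j)$$
is injective for $m\gg0$.

Take such an $m=p^e$. If $\eta\in H^d(S,-A)$ dies in $H^d(S^+,-A+\Gamma/(jp^e))$, then $F^e\eta$ dies in $H^d(S^+,-p^eA+\Gamma/j)$. So $F^e\eta=0$, and $\eta=0$. ∎

## 4. Anticanonical linear systems

In this section and the next, we work in Setting 2.2 and assume that $L=-K_X$ is ample. There is no restriction on $p$.

For $g\in H^0(X^+,tL)$, put
$$\mathbf B_m(g)=\mathbf B((m+1)L;g)\subset H^0(X,mL).$$
If $ML$ is globally generated, then Lemma 2.9(2) applies to $\mathbf B_m(g)$ whenever $m\ge t+nM$.

**Proposition 4.1.** *Suppose that $ML$ is globally generated. Let $0\le c\le n$, and let $f_i\in H^0(X,m_iL)$ for $1\le i\le c$, with $m_i\ge0$. Let $W$ be an irreducible component of $X_k\cap V(f_1,\dots,f_c)$ of dimension $d\ge1$, with its reduced structure. If $N\ge1$ and*
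$$m\ge nM+\sum m_i+(3n+1)(N+1),$$
*then the image of $H^0(X,mL)\to H^0(W,mL)$ has dimension greater than $N$.*

*Proof.* Append a system of parameters of $R$ to the list, as sections of degree $0$. We obtain $f_1,\dots,f_l$ with $l\le2n$, and $W$ is a component of their zero locus. Let $\mathfrak p$ be the ideal sheaf of $W$. There are an integer $e\ge1$ and a dense open subset $U_0$ of the regular locus of $W$ such that $\mathfrak p^e\subset(f_1,\dots,f_l)$ at every point of $U_0$.

We have $L^d\cdot W\ge1$ and $(N+1)^d>N$. So we can choose $r$ so large that $H^0(X,r(N+1)L)\to H^0(W,r(N+1)L)$ is surjective and
$$h^0(W,r(N+1)L)>N\binom{r+d-1}{d}.\tag{4.1}$$

Put $u_i=f_i^{1/(er)}$. Call $\alpha\in\mathbb N^l$ *good* if $u^\alpha\notin\mathfrak m_y\mathcal O_y^+$ for a Zariski dense set of closed points $y\in W$. The zero vector is good. Every good $\alpha$ has all $\alpha_i<er$, since the $f_i$ vanish on $W$. Choose a maximal good $\alpha$. By maximality, there is a dense open subset $U\subset U_0$ such that
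$$u^\alpha u_i\in\mathfrak m_y\mathcal O_y^+\qquad\text{for all $i$ and all closed }y\in U.\tag{4.2}$$

Let $y_1,\dots,y_N\in U$ be any closed points. By (4.1), there is a section $\varphi\in H^0(X,r(N+1)L)$ whose restriction to $W$ is nonzero and vanishes to order at least $r$ at each $y_j$. Put
$$h=\varphi^{1/r},\qquad g=u^\alpha h^{3n+1}.$$
Then $g\in H^0(X^+,tL)$ with $t\le\sum m_i+(3n+1)(N+1)$.

Fix $j$, and let $J=(\mathfrak m_{y_j},u_1,\dots,u_l)\mathcal O_{y_j}^+$. This ideal has at most $3n$ generators. Since $\mathfrak p^e\subset J^{er}$, every element of $\mathfrak p$ is integral over $J^r$. Hence so is $\varphi\in\mathfrak m_{y_j}^r+\mathfrak p$, and $h$ is integral over $J$. Theorem 2.6 gives $h^{3n+1}\in J$. By (4.2), we conclude that $g\in\mathfrak m_{y_j}\mathcal O_{y_j}^+$.

On the other hand, $\alpha$ is good. So there is a closed point $y\in W$ with $\varphi(y)\ne0$ and $u^\alpha\notin\mathfrak m_y\mathcal O_y^+$. At this point, $g\notin\mathfrak m_y\mathcal O_y^+$. By Lemma 2.9, some section in $\mathbf B_m(g)$ vanishes at $y_1,\dots,y_N$ but not at $y$.

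Thus any $N$ points of $U$ are zeros of a nonzero element of the image in $H^0(W,mL)$. This is impossible for a space of dimension at most $N$. ∎

The coefficient of $M$ in this bound does not depend on $N$. This allows us to bound $M$.

**Proposition 4.2.** *There is an integer $M_0=M_0(n)$ such that $mL$ is globally generated for all $m\ge M_0$.*

*Proof.* Let $M$ be the least positive integer such that $mL$ is globally generated for all $m\ge M$. Put
$$q=2^{n+1}n,\qquad s=q(n+1),\qquad N=\binom{n+s-1}{n},\qquad\kappa=(3n+1)(N+1).$$
For $1\le j\le n$, put $m_j=2^{j-1}(nM+\kappa)$. Then $m_j=nM+\kappa+\sum_{i<j}m_i$.

Fix a closed point $x$. We construct sections $f_j\in H^0(X,m_jL)$ lying in $\mathfrak m_x^s$ such that
$$\dim\big(X_k\cap V(f_1,\dots,f_j)\big)\le n-j.$$
Suppose that $f_1,\dots,f_{j-1}$ have been chosen. The sections of $m_jL$ lying in $\mathfrak m_x^s$ form a submodule of colength at most $N$. By Proposition 4.1, this submodule restricts nontrivially to each positive-dimensional component of $X_k\cap V(f_1,\dots,f_{j-1})$. Since $k$ is infinite, a single element $f_j$ restricts nontrivially to all of them.

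By (2.2), each $f_j^{1/q}$ lies in $\mathfrak m_x\mathcal O_x^+$. The degrees of these roots add up to less than $(nM+\kappa)/(2n)$.

Let $m\ge(nM+\kappa)/(2n)$. A generator of the socle of $H^n_x(X,-(m+1)L)$ stays nonzero on $X^+$ by Lemma 2.5, and it is killed by all the $f_j^{1/q}$. By Lemma 2.7, its image in $H^n_{\mathfrak m}(X,-(m+1)L)$ is nonzero. By (D1) and (D2), the point $x$ is not a base point of $mL$.

As $x$ was arbitrary,
$$M\le\frac{nM+\kappa}{2n}+1.$$
Hence $M\le\kappa/n+2$. ∎

**Lemma 4.3.** *Put $c=nM_0$. Then $H^j(X,mL)=0$ for $j>0$ and $m\ge n(n+1)c$.*

*Proof.* Let $\sigma\in\mathbf B_c(1)$, and let $\rho\colon Z\to X$ be a finite cover dominated by $X^+$. The functional defined by $\sigma$ on $H^n_{\mathfrak m}(X,-(c+1)L)$ vanishes on the kernel of pullback to $Z$. Since $E$ is injective, it extends to $H^n_{\mathfrak m}(Z,-(c+1)\rho^*L)$. By (2.1), this means that $\sigma\colon\mathcal O_X\to\mathcal O_X(cL)$ factors through $\rho_*\mathcal O_Z$.

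For $i<n$ and $m\ge0$, every class in $H^i_{\mathfrak m}(X,-(m+1)L)$ dies on some $Z$ by Theorem 2.4, and is therefore killed by $\sigma$. Dually,
$$\sigma\colon H^j(X,(m-c)L)\to H^j(X,mL)\quad\text{is zero for }j>0,\ m\ge0.\tag{4.3}$$

By Lemma 2.9(2), the system $\mathbf B_c(1)$ has no base points. Choose $\sigma_0,\dots,\sigma_n$ in it with no common zero. We show by induction on $r\le n$ that $H^j(X,mL)=0$ for $j>n-r$ and $m\ge r(n+1)c$.

The case $r=0$ is clear. For the inductive step, twist the exact Koszul complex of the $\sigma_i$ by $mL$. By the inductive hypothesis, its terms have no cohomology above degree $j$. Hence
$$H^j(X,(m-c)L)^{\oplus(n+1)}\to H^j(X,mL)$$
is surjective. It is zero by (4.3). ∎

**Theorem 4.4.** *There is an integer $b=b(n)>\max\{nM_0,n+1\}$ such that $H=bL$ is very ample. For any finite system of generators of $H^0(X,H)$, the image of the resulting embedding $X\subset\mathbb P^r_R$ is cut out scheme-theoretically by forms of degree $n+2$.*

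*Proof.* Put $L_1=n^2(n+1)M_0L$ and $H=(n+1)L_1$. The divisor $L_1$ is globally generated, and its positive multiples have no higher cohomology. So $\mathcal O_X(jL_1)$ is $0$-regular with respect to $L_1$ for $j\ge n+1$. By Mumford's theorem on regularity [Laz04, §1.8], the $R$-algebra $\bigoplus_{j\ge0}H^0(X,jH)$ is generated in degree one. In particular, $H$ is very ample.

Let $\mathcal I$ be the ideal sheaf of $X$ in $\mathbb P^r_R$. Generation in degree one gives $H^1(\mathcal I(n+1))=0$. For $i\ge2$ we have $H^{i-1}(X,(n+2-i)H)=0$, by Lemma 4.3 when $i\le n+1$ and by dimension otherwise. Hence $H^i(\mathcal I(n+2-i))=0$ for all $i\ge1$, and $\mathcal I(n+2)$ is globally generated. ∎

**Remark 4.5.** Suppose that $R$ is a DVR of mixed characteristic. The generic fibers are bounded by [KMM92], so Theorem 4.4 places the closed fibers in finitely many Hilbert schemes over $\mathbb Z$. This holds for all $p$ and includes nonreduced fibers. We will not need it.

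## 5. Bounded thickenings

Fix a closed point $x\in X$. Put $V=H^0(X,H)$, and let $V(r)\subset V$ be the submodule of sections lying in $\mathfrak m_x^r$. Put
$$s=2nb+1,\qquad s_j=js(n+1),\qquad\ell_j=\binom{n+s_j-1}{n}.$$
Let $\mathfrak a\subset\mathcal O_X$ be the base ideal of $V(s)$, and let $T_j$ be the closed subscheme defined by $\mathfrak a^j$. Since $\mathfrak m^sV\subset V(s)$, we have
$$\mathfrak m^s\mathcal O_X\subset\mathfrak a\subset\mathfrak m_x^s.\tag{5.1}$$

A section of very high order at $x$ has high order along all of $T_1$. The proof uses test ideals in the way that Demailly's approximation uses multiplier ideals (compare [DEL00]).

**Lemma 5.1.** *For $j\ge b$, every section in $V(s_j)$ vanishes on $T_j$.*

*Proof.* Let $\sigma\in V(s_j)$, and put $g=\sigma^{1/j}\in H^0(X^+,(b/j)L)$. By (2.2), we have $g\in\mathfrak m_x^s\mathcal O_x^+$. Lemma 2.9(1) gives $\mathbf B_b(g)\subset V(s)$. So every section in $\mathbf B_b(g)$ lies in $\mathfrak a$ at every point.

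Let $y\in T_1$ be a closed point, and let $J=\mathfrak a_y+\mathfrak m_y^r$ with $r\ge1$. Since $b\ge b/j+nM_0$, Lemma 2.9(2) gives $g\in J\mathcal O_y^+$. By Lemma 2.5,
$$\sigma=g^j\in J^j\mathcal O_y^+\cap\mathcal O_y=J^j.$$
This holds for every $r$, so $\sigma\in\mathfrak a_y^j$ by Krull's intersection theorem. ∎

**Proposition 5.2.** *For $j\ge b$, let $\Lambda_j$ be the image of $R$ in $\mathcal O_x/\mathfrak m_x^{s_j}$. This ring has length at most $\ell_j$. There is a closed embedding*
$$T_j\subset\mathbb P^{\ell_j-1}_{\Lambda_j},$$
*given by elements of $V$, whose image is cut out by forms of degree at most $j$. Every element of $V$ restricts to a linear form on $T_j$.*

*Proof.* The ring $\mathcal O_x/\mathfrak m_x^{s_j}$ has length $\ell_j$. Let $\mathfrak q=\ker(R\to\Lambda_j)$. Then $\mathfrak qV\subset V(s_j)$. Since $V$ generates $\mathcal O_X(H)$, Lemma 5.1 shows that $\mathfrak q$ vanishes on $T_j$.

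Choose $v_1,\dots,v_{\ell_j}\in V$ generating $V/V(s_j)$, and complete them to a system of generators of $V$ by elements of $V(s_j)$. In the resulting projective space, $T_j$ is cut out by the equations of $X$ and by products of $j$ linear forms representing elements of $V(s)$. By Theorem 4.4, we may take all these forms of degree at most $j$. The coordinates other than $v_1,\dots,v_{\ell_j}$ vanish on $T_j$ by Lemma 5.1. Setting them equal to zero and reducing modulo $\mathfrak q$ gives the result. ∎

In particular, $\mathfrak a\mathcal O_{T_j}$ is generated by linear forms. The identification of $T_j$ with the zero scheme of $\mathfrak a^j$ in $T_{j+1}$ is given by linear forms in both directions.

## 6. Regular Fano schemes in large residue characteristic

### 6.1. Ultraproducts

Fix a nonprincipal ultrafilter on $\mathbb N$. The words "almost all $i$" refer to it. For background, see [Sch10].

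Let $\Lambda_i$ be Artinian local rings of bounded length with algebraically closed residue fields $k_i$. Their ultraproduct $\Lambda$ is an Artinian local ring. Its residue field is the ultraproduct $k_\infty$ of the $k_i$, which is algebraically closed.

The ring $\Lambda$ is the filtered colimit of the products $\prod_{i\in U}\Lambda_i$, with $U$ in the ultrafilter. So a finite diagram of projective $\Lambda$-schemes and coherent sheaves determines a similar diagram over $\Lambda_i$ for almost all $i$. We call this its *approximation*. Concretely, one replaces each of the finitely many coefficients by a sequence representing it. Conversely, a sequence of diagrams described by boundedly many polynomials, of bounded degree and in boundedly many variables, is an approximation.

We use the following standard facts.

- **(U1)** Approximation commutes with fiber products, tensor operations, $\operatorname{Proj}\operatorname{Sym}$, Kähler differentials and Fitting ideals. It is exact and faithful on coherent sheaves. Hence it preserves lengths, and sums, products and inclusions of ideals.
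- **(U2)** Closed points of a projective $\Lambda$-scheme correspond to sequences of closed points of its approximations, up to equality for almost all $i$.
- **(U3)** Suppose that a diagram over $k_\infty$ has a model over a finitely generated subring $C\subset k_\infty$. The inclusion comes from homomorphisms $C\to k_i$, and the approximations are the base changes along these. We may invert any nonzero element of $C$. So dimension, smoothness, irreducibility, connectedness and ampleness pass to almost all approximations. Since ampleness is open, a divisor is also ample if almost all of its approximations are.

Exactness and faithfulness in (U1) express that $\Lambda[z_1,\dots,z_r]$ maps faithfully flatly to the ultraproduct of the rings $\Lambda_i[z_1,\dots,z_r]$. For fields this is the theorem of van den Dries–Schmidt [DS84]. The Artinian case follows from the local criterion of flatness.

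### 6.2. The limit and its resolution

**Setting 6.1.** We are given a sequence $X_i/R_i$ as in Setting 2.2, of the same dimension $n\ge2$. We assume that $L_i=-K_{X_i}$ is ample, that $\dim R_i\ge1$, and that $\operatorname{char}k_i\to\infty$. Thus $k_\infty$ has characteristic zero. Choose closed points $x_i$, and define $H_i$, $\mathfrak a_i$, $T_{i,j}$ and $\Lambda_{i,j}$ as in Section 5.

**Lemma 6.2.** *There is a regular quasi-excellent Noetherian formal scheme $\mathfrak X$ over $\mathbb Q$, with an ideal of definition $\mathfrak a$, having the following properties.*

1. *For each $j\ge b$, the scheme $V(\mathfrak a^j)$ is projective over the ultraproduct of the $\Lambda_{i,j}$. It is approximated by the $T_{i,j}$, compatibly with the inclusions and with the ideals $\mathfrak a_i$.*
2. *The local rings of $\mathfrak X$ at closed points have dimension $n$, and $\mathfrak a$ is nonzero in each of them.*

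*Proof.* By Proposition 5.2, for fixed $j$ the $T_{i,j}$ approximate a projective scheme $T_{\infty,j}$. The ideals $\mathfrak a_i$ and the inclusions $T_{i,j}\subset T_{i,j+1}$ also have bounded descriptions. We obtain compatible coherent ideals $\mathfrak a$ such that $T_{\infty,j}$ is the zero scheme of $\mathfrak a^j$ in $T_{\infty,j+1}$. The colimit $\mathfrak X$ is a Noetherian formal scheme with ideal of definition $\mathfrak a$ [EGA I, §10.6]. It lies over $\mathbb Q$.

The ring of an affine open subset is $\mathfrak a$-adically complete, and modulo $\mathfrak a$ it is of finite type over an Artinian ring. It is therefore quasi-excellent by Gabber's theorem [KS21].

Let $y$ be a closed point, approximated by points $y_i$. The quotient $\mathcal O_{\mathfrak X,y}/\mathfrak m_y^r$ can be computed on $T_{\infty,j}$ for any $j\ge\max\{r,b\}$. By (U1), it has the same length as $\mathcal O_{y_i}/\mathfrak m_{y_i}^r$, namely $\binom{n+r-1}{n}$. This holds for every $r$, so $\mathcal O_{\mathfrak X,y}$ is regular of dimension $n$.

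Finally, $T_{i,b}$ is supported in the closed fiber by (5.1). That fiber has dimension less than $n$, because $\dim R_i\ge1$. So $\dim T_{\infty,b}<n$ by (U3), and $\mathfrak a_y\ne0$. ∎

We now apply Temkin's principalization [Tem18, Theorems 1.1.11 and 1.1.13]. For a closed subscheme of a regular quasi-excellent Noetherian formal scheme over $\mathbb Q$, it provides a sequence of blowups supported over that subscheme, whose source is regular and on which the pullback of the subscheme is a divisor with simple normal crossing support.

We apply it to $V(\mathfrak a)$. The centers are then defined by open ideals, so the composite $\mu\colon\mathfrak Y\to\mathfrak X$ is the blowup of a single open ideal $I$. Replacing $I$ by $\mathfrak aI$, we may assume that $I\subset\mathfrak a$.

Let $E_0,\dots,E_r$ be the components of the support of $V(\mathfrak a\mathcal O_{\mathfrak Y})$. They are smooth projective $k_\infty$-varieties of dimension $n-1$. For integers $g_l,h_l>0$ and $a_l\ge0$, we have
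$$\mathfrak a\mathcal O_{\mathfrak Y}=\mathcal O\big(-\textstyle\sum g_lE_l\big),\qquad I\mathcal O_{\mathfrak Y}=\mathcal O\big(-\sum h_lE_l\big),\qquad\operatorname{Fitt}_0\Omega_{\mathfrak Y/\mathfrak X}=\mathcal O\big(-\sum a_lE_l\big).\tag{6.1}$$
Here we use that a projective birational morphism of regular schemes is a local complete intersection morphism. Its Jacobian ideal is therefore invertible and defines the relative canonical divisor.

**Proposition 6.3.** *For almost all $i$, there is a projective birational morphism $\mu_i\colon Y_i\to X_i$, an isomorphism over $X_i\setminus T_{i,1}$, with the following properties.*

1. *The scheme $Y_i$ is regular and integral. For each $j\ge b$, the schemes $\mu_i^{-1}(T_{i,j})$ approximate $\mu^{-1}(V(\mathfrak a^j))$.*
2. *The approximations $E_{l,i}$ of the $E_l$ are prime divisors on $Y_i$ whose sum has simple normal crossings.*
3. *We have $\mathfrak a_i\mathcal O_{Y_i}=\mathcal O_{Y_i}(-\sum g_lE_{l,i})$ and $K_{Y_i/X_i}=\sum a_lE_{l,i}$.*

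*Proof.* Choose $c\ge b$ with $\mathfrak a^c\subset I$. Let $I_i\supset\mathfrak a_i^c$ be the ideal such that $I_i/\mathfrak a_i^c$ approximates $I/\mathfrak a^c$.

The kernel of the map from $\operatorname{Sym}I$ to the Rees algebra of $I$ is generated in degrees at most some $e$. So $\mathfrak Y$ is cut out in $\mathbb P(I)$ by the kernel of $\operatorname{Sym}^eI\to I^e$. Define $Y_i\subset\mathbb P(I_i)$ by the kernel of $\operatorname{Sym}^eI_i\to I_i^e$.

By right exactness of tensor products, the restriction of $\mathfrak Y$ over $V(\mathfrak a^j)$ is cut out by the kernel of
$$\operatorname{Sym}^e(I/\mathfrak a^jI)\to I^e/\mathfrak a^jI^e.$$
The same holds for $Y_i$. This map can be computed on $V(\mathfrak a^{j+ce})$, so (U1) gives the assertion about approximations in (1).

Every closed point of $\mathfrak Y$ has embedding dimension $n$. The fibers of $\mu$ over closed points are connected, by Zariski's main theorem. For almost all $i$, the same statements hold for $Y_i$ over all closed points of $T_{i,1}$. Indeed, otherwise we could choose an offending point for almost every $i$, and (U1)–(U3) would produce an offending point in the limit.

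The blowup $Y_i'$ of $I_i$ is an integral closed subscheme of $Y_i$, and the two agree over $X_i\setminus T_{i,1}$. Let $y\in Y_i'$ be a closed point over $T_{i,1}$. The surjection $\mathcal O_{Y_i,y}\to\mathcal O_{Y_i',y}$ has a source of embedding dimension $n$ and a target of dimension $n$. It is therefore an isomorphism of regular local rings. Thus $Y_i'$ is regular, and it is open and closed in $Y_i$. It meets every fiber over a closed point, and these fibers are connected. Hence $Y_i'=Y_i$, which proves (1).

By (U3), each $E_{l,i}$ is smooth and irreducible of dimension $n-1$, and all their nonempty intersections are smooth of the expected dimension. This proves (2).

For (3), let $\mathfrak b_i$ and $\mathfrak b_i'$ be the ideals on $Y_i$ corresponding to the two sides of the first, or of the third, identity in (6.1). The ideal on $\mathfrak Y$ contains $\mathfrak a^j\mathcal O_{\mathfrak Y}$ for some $j\ge b$. By (U1), modulo $\mathfrak a_i^{j+1}$ the ideals $\mathfrak b_i$ and $\mathfrak b_i'$ agree and contain $\mathfrak a_i^j$. By Nakayama's lemma, both contain $\mathfrak a_i^j\mathcal O_{Y_i}$ at points over $T_{i,1}$, so they agree there. Elsewhere both are the unit ideal. ∎

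### 6.3. Proofs of Theorems A and B

*Proof of Theorem A.* Suppose that the theorem fails for some bound on the dimension. Then there are counterexamples $(X_i,\Gamma_i)$ whose residue characteristics tend to infinity. Apply Lemma 2.3 with at least one power series variable, choosing the number of variables so that all dimensions become equal and at least $2$. We may then assume that we are in Setting 6.1. We verify the hypotheses of Proposition 3.2 for almost all $i$.

*Step 1: the choice of $S$.* Let $H$ denote $\mathcal O(1)$ on $V(\mathfrak a^b)$; it is approximated by the $H_i$. The divisor $-\sum h_lE_l$ is $\mu$-ample. So, for small $\delta>0$, the numbers $\theta_l=\delta h_l$ satisfy
$$0<\theta_l<g_l,\qquad\mu^*H-\textstyle\sum\theta_lE_l\ \text{ is ample on each of }E_0,\dots,E_r.\tag{6.2}$$
These conditions are open. Hence we can choose rational $\theta_l$ satisfying (6.2) such that the numbers
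$$\frac{a_l+1}{g_l+\theta_l}\qquad(0\le l\le r)$$
are distinct. Let $\lambda$ be the least of them, attained at $l=0$ say, and put $S=E_0$.

On $Y_i$, put
$$S_i=E_{0,i},\qquad G_i=\textstyle\sum g_lE_{l,i},\qquad\Theta_i=\sum\theta_lE_{l,i},\qquad D_i=\lambda(G_i+\Theta_i).$$
Then
$$D_i-K_{Y_i/X_i}=S_i+\sum_{l\ge1}\beta_lE_{l,i},\qquad\beta_l=\lambda(g_l+\theta_l)-a_l<1.$$
This is condition (2) of Proposition 3.2.

*Step 2: ampleness.* The morphism $\mu_i$ is a log resolution of $\mathfrak a_i$. So $\min_l(a_l+1)/g_l$ is the log canonical threshold of $\mathfrak a_i$ [Kol13, §2.1]. Testing the threshold on the blowup of $x_i$ and using (5.1), we obtain
$$\lambda\le\frac ns<\frac1{2b}.\tag{6.3}$$

The divisor $\mu_i^*H_i-G_i$ is globally generated, by the definition of $\mathfrak a_i$. By (6.2) and (U3), the divisor $\mu_i^*H_i-\Theta_i$ is ample on every $E_{l,i}$, and hence is $\mu_i$-ample. It is also nef. Indeed, for a curve $Z$ in the closed fiber not contained in the support of $G_i$, we have
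$$(\mu_i^*H_i-\Theta_i)\cdot Z\ge(\mu_i^*H_i-G_i)\cdot Z\ge0.$$

Now write
$$\mu_i^*L_i-D_i=\lambda(\mu_i^*H_i-G_i)+\lambda(\mu_i^*H_i-\Theta_i)+(1-2b\lambda)\mu_i^*L_i.$$
The sum of the first two terms is nef and $\mu_i$-ample. The last term is the pullback of an ample divisor, by (6.3). So the whole sum is ample, which is condition (1).

*Step 3: $+$-injectivity.* On the smooth $k_\infty$-variety $S$, consider
$$A_S=-\Big(K_S+\sum_{l\ge1}\beta_lE_l|_S\Big).$$
Its fractional part has simple normal crossing support. By adjunction, its approximation on $S_i$ is $\mathbb Q$-linearly equivalent to the restriction of $\mu_i^*L_i-D_i$. So $A_S$ is ample, by Step 2 and (U3).

Take the model of $(S,A_S)$ over a ring $C$ given by Proposition 3.3. By (U3), the approximations are base changes of this model along maps $C\to k_i$. Hence they are $+$-injective for almost all $i$, which is condition (3).

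Proposition 3.2 now shows that, for almost all $i$, the pair $(X_i,\varepsilon\Gamma_i)$ is globally $+$-regular for all sufficiently small $\varepsilon$. This contradicts the choice of the sequence. ∎

*Proof of Theorem B.* (1) By Lemma 2.3 and flat base change, we may assume that we are in Setting 2.2. By Kodaira's lemma, there is an effective divisor $\Gamma$ such that $A-\varepsilon\Gamma$ is ample for all small $\varepsilon>0$. By Theorem A,
$$H^j_{\mathfrak m}(X,-A)\to H^j_{\mathfrak m}(X^+,-A+\varepsilon\Gamma)$$
is injective for small $\varepsilon$. The target vanishes for $j<n$ by Theorem 2.4. Now apply (2.1).

(2) Let $R\subset R'$ be a finite extension of domains, and let $Z$ be the normalization of a component of $X\otimes_RR'$ dominating $X$. A splitting for $Z\to X$ gives a retraction $R'\to H^0(Z,\mathcal O_Z)\to R$. So $R$ is a splinter. Consequently $H^j_{\mathfrak m}(R)$ injects into $H^j_{\mathfrak m}(R^+)$, which vanishes for $j<\dim R$ by [HH92, Bha20].

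(3) Given an effective divisor $\Gamma$, choose $e$ such that $(X,p^{-e}\Gamma)$ is globally $+$-regular. The finite cover $F^e$ then gives a splitting of $\mathcal O_X\to F^e_*\mathcal O_X(\Gamma)$. ∎

### 6.4. Examples

Let $\mathcal V$ be a complete DVR with algebraically closed residue field of characteristic $p$, and with a uniformizer $\pi$ such that $p\in(\pi^p)$. It may have mixed characteristic. Both examples below adapt familiar failures of $F$-purity.

**Example 6.4.** Let $X\subset\mathbb P^{p+1}_{\mathcal V}$ be defined by $\sum_{i=0}^{p+1}x_i^{p+1}=0$. It is smooth over $\mathcal V$, has dimension $p+1$, and satisfies $\omega_X=\mathcal O_X(-1)$.

On $X^+$, the $p$-th power of $\sum x_i^{1+1/p}$ is divisible by $p$. So this sum is divisible by $\pi$. Multiplying it by $x_0^{p-1-1/p}$ expresses $x_0^p$ as a combination of $\pi,x_1,\dots,x_{p+1}$ with global sections as coefficients. Hence the nonzero class
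$$\Big[\frac{x_0^p}{\pi x_1\cdots x_{p+1}}\Big]\in H^{p+1}_{\mathfrak m}(X,K_X)$$
dies on $X^+$. By (D3), the scheme $X$ is not globally $+$-regular. Thus $p_0(n)$ exceeds every prime less than $n$.

**Example 6.5** (compare [CTW18]). Suppose that $p\equiv2\pmod3$, and let $N\ge p$ be a multiple of $3$. Put
$$R=\mathcal V[[x,y,z]]/(x^3+y^3+z^3+\pi^N).$$
Blowing up the closed point is crepant, and it leaves at most one singular point, given by the same equation with $N-3$ in place of $N$. After $N/3$ steps we reach a regular threefold $X$ with $K_X\sim0$. So $-K_X$ is nef and big over $R$.

Modulo $\pi^p$ we have $x^{2p}=\pm x(y^3+z^3)^{(2p-1)/3}$, and therefore $x^{2p}\in(y^p,z^p,\pi^p)$. Taking $p$-th roots and using $p\in(\pi^p)$ gives $x^2\in(y,z,\pi)R^+$. But $x^2\notin(y,z,\pi)R$. So $R$ is not a splinter, and $X$ is not globally $+$-regular. This happens for arbitrarily large $p$.
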